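\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[a4paper,left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\def\E{\mathrm{E}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\F{\mathcal{F}}
\def\one{\mathbf{1}}
\def\OPT{\mathrm{OPT}}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Approximability of the minimum volume enclosing simplex in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimum volume enclosing simplex of $n$ points in $\R^d$ is a standard estimate of the pure components behind mixed data, and is NP-hard to compute. The largest simplex inside the convex hull of the points can be approximated within a factor exponential in $d$, but for the smallest simplex around them the available guarantees are of order $d^{(1/2+o(1))d}$. We show that the correct exponent is $1/4$. Rounding a semidefinite relaxation gives, in deterministic polynomial time, an enclosing simplex whose volume is within a factor $\{O(d^{1/4}\log^{3/4}n)\}^{d+1}$ of the minimum, for every input. Under the planted clique conjecture, no polynomial-time algorithm achieves the factor $d^{(1/4-\epsilon)d}$, even when $n\le 3d$. Among worst-case assumptions, the exponential time hypothesis excludes the factor $d^{(1/6-\epsilon)d}$, and $\mathrm{P}\ne\mathrm{NP}$ excludes $C^d$ for every constant $C$.
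\end{abstract}

\section{Introduction}
Observations that are convex combinations of a few unknown components arise in remote sensing, topic modelling and non-negative matrix factorisation \citep{craig1994,fu2019,gillis2020}. A long-established way to estimate the components is to take the vertices of the smallest simplex containing the data. There are polynomial-time algorithms for this in two and three dimensions \citep{orourke1986,zhou2002}. When the dimension $d$ is part of the input the problem is NP-hard \citep{packer2002}, and practitioners rely on local optimisation \citep{chan2009}.

The companion problem of finding the largest simplex \emph{inside} the convex hull of the data \citep{gritzmann1995} is well understood. The approximation factor $O(d)^{d/2}$ of \citet{khachiyan1995} was lowered to $O(\log d)^{d/2}$ by \citet{disumma2015} and to $e^{d/2+o(d)}$ by \citet{nikolov2015}, and achieving $c^d$ is NP-hard for some $c>1$ \citep{disumma2015}.

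No such account has been available for the enclosing simplex. Every convex body lies in a simplex of at most $O(d)^{d/2}$ times its volume, by a randomised construction of \citet{galicer2019} that improves on \citet{chakerian1973}, and this is sharp for the ball. Comparison with the volume of the convex hull thus gives factors of order $d^{(1/2+o(1))d}$. To our knowledge, no better guarantee was known for arbitrary inputs, and a factor $C^d$ had not been ruled out.

We close this gap, up to lower-order terms in the exponent and assuming the planted clique conjecture: \emph{for polynomially many points, the best approximation factor achievable in polynomial time is $d^{(1/4+o(1))d}$}. The upper bound (Theorem~\ref{thm:upper}) is unconditional. The lower bound (Theorem~\ref{thm:lower}) has weaker versions under worst-case hypotheses, and in particular there is no analogue of Nikolov's theorem unless $\mathrm{P}=\mathrm{NP}$.

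Several ingredients have precedents. We normalise the data by a $D$-optimal design, as do \citet{khachiyan1995} and \citet{nikolov2015}. The feasible set of our relaxation resembles that of \citet{peng2007} for $k$-means clustering. Hardness of approximation for quadratic and norm maximisation over polytopes goes back to \citet{bellare1995} and \citet{brieden2002}. Planted cliques have been used to prove hardness for sparse principal components \citep{berthet2013} and for certifying restricted isometry \citep{koiran2014,wang2016}.

The central observation is that an enclosing simplex embeds the data so that their dot products form the kernel of a reversible Markov chain, and that the determinant of this kernel controls the volume. Such kernels can be optimised over a convex set. If the best determinant is large, the rows of the kernel supply good facets. If it is small, every enclosing simplex is large and nearly generic facets will do. The two cases balance at the exponent $1/4$.

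\section{Enclosing simplices as dot product kernels}\label{sec:kernels}
Throughout, the input consists of points $p_1,\ldots,p_n\in\Q^d$ which affinely span $\R^d$, and $\OPT$ is the least volume of a simplex containing them. Write $D=d+1$ and $[n]=\{1,\ldots,n\}$. Let $\F\subseteq\R^n$ be the $D$-dimensional space of affine functions evaluated at the points. It has a basis $\one,\phi_1,\ldots,\phi_d$, where $\one$ is the constant function and $\phi_i(j)$ is the $i$th coordinate of $p_j$. Conversely, every rational $D$-dimensional subspace of $\R^n$ containing $\one$ arises in this way, by choosing such a basis. Inequalities between vectors are coordinatewise. Given an inner product on $\F$, we write $\det(f_1,\ldots,f_D)$ for the \emph{absolute} determinant in orthonormal coordinates.

\begin{definition}[Partition of unity]
A \emph{partition of unity} is a basis $f_1,\ldots,f_D$ of $\F$ with $f_i\ge0$ and $\sum_i f_i=\one$.
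\end{definition}

The following reformulation is standard; see, e.g., \citet{chan2009}.

\begin{lemma}[Enclosing simplices are partitions of unity]\label{lem:bary}
Barycentric coordinates put enclosing simplices, with ordered vertices, in bijection with partitions of unity. The simplex corresponding to $f_1,\ldots,f_D$ has volume
\[
\frac{\det(\one,\phi_1,\ldots,\phi_d)}{d!\,\det(f_1,\ldots,f_D)}.
\]
\end{lemma}
\begin{proof}
The bases of affine functions that sum to one are exactly the barycentric coordinate systems of simplices, and a simplex contains a point when its barycentric coordinates are non-negative there. If the vertices are $a_1,\ldots,a_D$, the matrix of coefficients of the $f_i$ in the basis $\one,\phi_1,\ldots,\phi_d$ is the inverse of the matrix with columns $(1,a_i)$. The latter has absolute determinant $d!$ times the volume.
\end{proof}

The problem is therefore to maximise a determinant. Two operations help to produce feasible solutions.

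\begin{lemma}[Repairing a basis]\label{lem:repair}
Let $f_1,\ldots,f_D$ be a basis of $\F$.
\begin{enumerate}
\item[(a)] Any given $f_i$ can be replaced by one of $\one+f_i$, $\one-f_i$ without decreasing the determinant.
\item[(b)] If all $f_i\ge0$ and $\sum_i f_i\le\one$, then adding $\one-\sum_i f_i$ to a suitable member gives a partition of unity, without decreasing the determinant.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from multilinearity and $2f_i=(\one+f_i)-(\one-f_i)$. For (b), write $\one=\sum_i c_if_i$. Evaluating at any point gives $\max_i|c_i|\ge1$, and replacing $f_i$ by $\one-\sum_{l\ne i}f_l$ multiplies the determinant by $|c_i|$.
\end{proof}

Now let $\pi$ be a probability distribution on $[n]$ for which $\langle f,g\rangle=\E_\pi(fg)$ is an inner product on $\F$. Represent the $j$th point by the vector $v_j\in\F$ satisfying $\langle v_j,f\rangle=f(j)$ for all $f\in\F$. Writing $f\otimes f$ for the operator $g\mapsto\langle f,g\rangle f$, we have
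\begin{equation}\label{eq:isotropy}
\sum_j\pi_j\,v_j=\one,\qquad \sum_j\pi_j\,v_j\otimes v_j=I.
\end{equation}

\begin{definition}[Admissible operator]
A self-adjoint operator $X$ on $\F$ is \emph{admissible} if
\[
0\preceq X\preceq I,\qquad X\one\le\one,\qquad \langle v_j,Xv_l\rangle\ge0\quad\text{for all }j,l\in[n].
\]
\end{definition}

Thus the embedded points $X^{1/2}v_j$ have non-negative dot products, and each row of the resulting kernel has mean at most one under $\pi$.

\begin{lemma}[Enclosing simplices give admissible operators]\label{lem:relax}
For every partition of unity there is an admissible $X$ with $\det X\ge D^D\det(f_1,\ldots,f_D)^2$.
\end{lemma}
\begin{proof}
The numbers $m_i=\E_\pi f_i$ are positive and sum to one. Let $X=\sum_i f_i\otimes f_i/m_i$. Then $X\one=\sum_if_i=\one$ and $\langle v_j,Xv_l\rangle=\sum_i f_i(j)f_i(l)/m_i\ge0$. By the Cauchy--Schwarz inequality,
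\[
0\le\langle g,Xg\rangle=\sum_i\{\E_\pi(f_ig)\}^2/m_i\le\sum_i\E_\pi(f_ig^2)=\lVert g\rVert^2 .
\]
Finally, $\det X=\det(f_1,\ldots,f_D)^2/\prod_im_i$, and $\prod_i m_i\le D^{-D}$.
\end{proof}

\section{Semidefinite approximation of the smallest enclosing simplex}\label{sec:algorithm}
Admissible operators form a convex set on which $\log\det$ is concave, so the bound in Lemma~\ref{lem:relax} can be optimised efficiently. We return from an operator to a simplex in two ways. The first uses rows $Xv_j$ of the kernel, which are already non-negative. The second uses functions $\one\pm g$ with $|g|\le\one$.

\begin{definition}[Semidefinite approximation of the enclosing simplex]\label{def:algorithm}
Let $\Lambda=\lceil\log_2(3n^3)\rceil$ and $b=\lceil2(D\Lambda)^{1/2}\rceil$.
\begin{enumerate}
\item Find $\pi$ such that $\lVert v_j\rVert^2\le2D$ for all $j\in[n]$.
\item Find an admissible $X$ whose determinant is at least $2^{-D}$ times the largest possible.
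\item Choose $j_1,\ldots,j_D$ in turn. Among the indices $j$ for which the squared distance from $v_j$ to the span of $v_{j_1},\ldots,v_{j_{i-1}}$ is at least $(D-i+1)/2$, let $j_i$ minimise
\[
\Phi_i=\sum_{l=1}^n\prod_{h=1}^i\left\{1+\frac{(Xv_{j_h})(l)}{2D}\right\}.
\]
The first basis consists of the vectors $Xv_{j_i}/(2D\Lambda)$.
\item Find orthogonal $g_1,\ldots,g_D\in\F$ with $|g_i|\le\one$ and $\lVert g_i\rVert\ge(D-i+1)^{1/2}/(2b)$. The second basis consists of the vectors $(\one\pm g_i)/(2D)$, with signs chosen in turn by Lemma~\ref{lem:repair}(a).
\item Apply Lemma~\ref{lem:repair}(b) to both bases, and let $\hat\Sigma$ be the smaller of the two resulting simplices.
\end{enumerate}
\end{definition}

\begin{theorem}[Approximation guarantee]\label{thm:upper}
The procedure of Definition~\ref{def:algorithm} can be carried out in deterministic polynomial time. The simplex $\hat\Sigma$ contains $p_1,\ldots,p_n$ and satisfies
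\[
\vol(\hat\Sigma)\le\left(14\,D^{1/4}\Lambda^{3/4}\right)^{D}\OPT .
\]
In particular, the factor is $d^{(1/4+o(1))d}$ whenever $\log n=d^{o(1)}$.
\end{theorem}

The details are in the appendix. In outline, write $\det X=\tau^D$. Up to constants and powers of $\Lambda$, the first basis loses a factor $\tau^{-1/2}$ per dimension against the bound of Lemma~\ref{lem:relax}, and the second loses $(\tau D)^{1/2}$. The product of the two losses does not depend on $\tau$, so one of them is at most $D^{1/4}$.

\section{Matching the exponent}\label{sec:hardness}
We use two standard hypotheses besides $\mathrm P\ne\mathrm{NP}$. The \emph{planted clique conjecture} \citep{jerrum1992,kucera1995,berthet2013} states that, for each fixed $\gamma\in(0,1/2)$, no randomised polynomial-time test distinguishes the random graph $G(N,1/2)$ from the same graph with a clique added on $\lceil N^{1/2-\gamma}\rceil$ random vertices, with both error probabilities tending to zero. The \emph{exponential time hypothesis} \citep{impagliazzo2001} states that, for some $c>0$, 3-SAT on $N$ variables cannot be decided in time $O(2^{cN})$.

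An algorithm \emph{achieves the factor} $\rho$ if it returns a number between $\OPT$ and $\rho\,\OPT$, with probability at least $2/3$ if it is randomised. It need not return a simplex.

\begin{theorem}[Hardness of approximation]\label{thm:lower}
Fix $\epsilon>0$ and $C\ge1$. The following hold even for inputs with $n\le3d$.
\begin{enumerate}
\item[(a)] Under the planted clique conjecture, no randomised polynomial-time algorithm achieves the factor $d^{(1/4-\epsilon)d}$.
\item[(b)] Under the exponential time hypothesis, no deterministic polynomial-time algorithm achieves the factor $d^{(1/6-\epsilon)d}$.
\item[(c)] It is NP-hard to achieve the factor $C^d$.
\end{enumerate}
\end{theorem}

All three parts pass through one intermediate problem: deciding whether a polytope of probability vectors contains a sparse vector or only well-spread ones.

\begin{definition}[System]
A \emph{system} of size $S$ on $q$ letters, where $2\le q\le S$, consists of a non-zero cone $\mathcal C=\{x\ge0:Lx=0\}$ in at most $S$ variables and a linear map $Y$ into $\R^q$, both rational. We require $Yx\ge0$ and $m(x):=\sum_a(Yx)_a>0$ for all non-zero $x\in\mathcal C$. Let $\mathcal P=\{x\in\mathcal C:m(x)=1\}$. A point $x\in\mathcal P$ is \emph{$K$-sharp} if $Yx$ is the uniform distribution on some $K$ letters. The system is \emph{$\eta$-flat} if $\lVert Yx\rVert_2\le\eta$ for all $x\in\mathcal P$.
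\end{definition}

Any non-empty polytope in non-negative variables, with a linear map to probability vectors, takes this form after adding slack variables and one homogenising variable.

The difficulty is that a hard instance supplies one sharp point, whereas a small simplex needs $D$ independent functions with a prescribed sum. We therefore ask for a family of sharp points whose average is controlled by a known point. \citet{feige1998} use a similar covering condition for the chromatic number.

\begin{definition}[Centre and cover]
A \emph{centre} of a system is a point $u\in\mathcal P$ with positive coordinates such that $Yu$ is uniform on all $q$ letters and $x\le Su$ for every $x\in\mathcal P$. For $\kappa\ge1$, a \emph{$(K,\kappa)$-cover} is a list of $q$ points, each $K$-sharp, whose average $\bar x$ satisfies $Y\bar x=Yu$ and $\bar x\le\kappa u$.
\end{definition}

\begin{lemma}[From systems to point sets]\label{lem:reduction}
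Suppose we are given a system, a centre and an integer $t\ge1$, and let $M=Sq^t$. In time polynomial in $M$ and the input length, one can construct $n\le3d$ points in dimension $d\le4M\log_2M$, and a number $V>0$ with rational square, such that
\begin{enumerate}
\item[(i)] if the system has a $(K,\kappa)$-cover, then $\OPT\le V(14\kappa K^{t/2})^{D}$;
\item[(ii)] if the system is $\eta$-flat, then $\OPT\ge V(\sqrt2\,\eta^t)^{-D}$.
\end{enumerate}
\end{lemma}

The ratio of these two bounds is at least
\begin{equation}\label{eq:gap}
\left\{\frac{(\eta\sqrt K)^{-t}}{20\kappa}\right\}^{D}.
\end{equation}
The gap $1/(\eta\sqrt K)$ and the number of letters are raised to the power $t$, while $S$ and $\kappa$ are paid for only once. For large $t$, the size of the system therefore has no effect on the exponent, and a crude centre is enough.

\begin{lemma}[Transfer of exponents]\label{lem:transfer}
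Fix $0<\alpha<\beta$, and suppose that a polynomial-time algorithm achieves the factor $d^{\alpha d}$ when $n\le3d$. Given an integer $K$ and a system with $q$ sufficiently large, one can then distinguish, in time polynomial in $S$ and the input length, between the case that there is a $K$-sharp point and the case that the system is $\eta$-flat with $\eta\sqrt K\le q^{-\beta}$.
\end{lemma}

Both lemmas, and parts (b) and (c) of Theorem~\ref{thm:lower}, are proved in the appendix. For part (a) we need the restricted isometry property of bounded orthonormal systems, due to \citet{rudelson2008}, in the form given by \citet[Theorem~12.31]{foucart2013}. It implies the following. Let $B$ be a $q\times J$ matrix whose rows are independent copies of a random vector in $\{-1,1\}^J$ with identity second moment matrix. If $q\ge C_0s\log^4J$, for an absolute constant $C_0$, then with probability tending to one as $J\to\infty$,
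\begin{equation}\label{eq:rip}
\lVert Bw\rVert_2^2\le2q\lVert w\rVert_2^2\quad\text{for every $w$ with at most $s$ non-zero entries.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
We may assume $\epsilon<1/4$. Let $\gamma=\epsilon/3$, $q=\lfloor N/2\rfloor$, $K=\lfloor N^{1/2-\gamma}/3\rfloor$ and $s=\binom K2$. Fix two disjoint sets of $q$ vertices, and let $A\in\{-1,1\}^{q\times q}$ record the edges between them, with $+1$ for an edge. Let $B$ be the $q\times\binom q2$ matrix with entries $B_{v,\{a,a'\}}=A_{va}A_{va'}$. Consider the polytope of pairs $(y,w)$ with
\[
y\ge0,\quad\sum_vy_v=K,\qquad 0\le w\le\one,\quad\sum_{\{a,a'\}}w_{\{a,a'\}}=s,\qquad K^2y\le K\one+2Bw,
\]
and the map $Y(y,w)=y/K$. If the polytope is empty, we report that there is no planted clique.

Suppose a clique is planted. With probability tending to one it contains a set $Z$ of $K$ row vertices and a set $Z'$ of $K$ column vertices. Let $y$ be the indicator of $Z$, and $w$ the indicator of the pairs inside $Z'$. Then
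\[
K+2(Bw)_v=\Big(\sum_{a\in Z'}A_{va}\Big)^2,
\]
which is non-negative for all $v$ and equals $K^2$ for $v\in Z$. Hence $(y,w)$ is a $K$-sharp point.

Suppose no clique is planted. The rows of $B$ are independent and identically distributed, with identity second moment matrix, and $s=O(q^{1-2\gamma})$. So \eqref{eq:rip} holds with probability tending to one. Every feasible $w$ is a convex combination of zero-one vectors with $s$ ones, so that $\lVert Bw\rVert_2\le(2qs)^{1/2}\le K\sqrt q$. Since $0\le K^2y\le K\one+2Bw$, we obtain $\lVert y\rVert_2\le3\sqrt q/K$. The system is therefore $\eta$-flat, where for large $q$
\[
\eta\sqrt K=3q^{1/2}K^{-3/2}\le q^{-(1/4-2\gamma)}.
\]

By Lemma~\ref{lem:transfer}, with $\alpha=1/4-\epsilon$ and $\beta=1/4-2\gamma$, an algorithm achieving the factor $d^{\alpha d}$ would detect the planted clique in polynomial time. If that algorithm is randomised, we take the median of $N$ runs to make its error probability vanish.
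\end{proof}

\section{Conclusion}
The smallest simplex around polynomially many points can be approximated within $d^{(1/4+o(1))d}$ in polynomial time, and under the planted clique conjecture the constant $1/4$ cannot be lowered. Enclosing a point set is thus much harder than inscribing a simplex in its convex hull. Under worst-case assumptions our bounds do not meet: the exponential time hypothesis places the exponent between $1/6$ and $1/4$, and from $\mathrm P\ne\mathrm{NP}$ alone we have excluded only the factors $C^d$.

\begin{thebibliography}{}

\bibitem[Barak et~al., 2011]{barak2011}
Barak, B., Raghavendra, P., and Steurer, D. (2011).
\newblock Rounding semidefinite programming hierarchies via global correlation.
\newblock In {\em Proceedings of FOCS}.

\bibitem[Bellare and Rogaway, 1995]{bellare1995}
Bellare, M. and Rogaway, P. (1995).
\newblock The complexity of approximating a nonlinear program.
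\newblock {\em Mathematical Programming}, 69:429--441.

\bibitem[Berthet and Rigollet, 2013]{berthet2013}
Berthet, Q. and Rigollet, P. (2013).
\newblock Computational lower bounds for sparse {PCA}.
\newblock {\em arXiv preprint arXiv:1304.0828}.

\bibitem[Brieden, 2002]{brieden2002}
Brieden, A. (2002).
\newblock Geometric optimization problems likely not contained in {APX}.
\newblock {\em Discrete and Computational Geometry}, 28:201--209.

\bibitem[Chakerian, 1973]{chakerian1973}
Chakerian, G.~D. (1973).
\newblock Minimum area of circumscribed polygons.
\newblock {\em Elemente der Mathematik}, 28:108--111.

\bibitem[Chan et~al., 2009]{chan2009}
Chan, T.-H., Chi, C.-Y., Huang, Y.-M., and Ma, W.-K. (2009).
\newblock A convex analysis-based minimum-volume enclosing simplex algorithm for hyperspectral unmixing.
\newblock {\em IEEE Transactions on Signal Processing}, 57:4418--4432.

\bibitem[Craig, 1994]{craig1994}
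Craig, M.~D. (1994).
\newblock Minimum-volume transforms for remotely sensed data.
\newblock {\em IEEE Transactions on Geoscience and Remote Sensing}, 32:542--552.

\bibitem[Di~Summa et~al., 2015]{disumma2015}
Di~Summa, M., Eisenbrand, F., Faenza, Y., and Moldenhauer, C. (2015).
\newblock On largest volume simplices and sub-determinants.
\newblock In {\em Proceedings of SODA}. arXiv:1406.3512.

\bibitem[Dinur, 2007]{dinur2007}
Dinur, I. (2007).
\newblock The {PCP} theorem by gap amplification.
\newblock {\em Journal of the ACM}, 54(3):12.

\bibitem[Egorychev, 1981]{egorychev1981}
Egorychev, G.~P. (1981).
\newblock The solution of van der {W}aerden's problem for permanents.
\newblock {\em Advances in Mathematics}, 42:299--305.

\bibitem[Falikman, 1981]{falikman1981}
Falikman, D.~I. (1981).
\newblock Proof of the van der {W}aerden conjecture regarding the permanent of a doubly stochastic matrix.
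\newblock {\em Mathematical Notes}, 29:475--479.

\bibitem[Feige and Kilian, 1998]{feige1998}
Feige, U. and Kilian, J. (1998).
\newblock Zero knowledge and the chromatic number.
\newblock {\em Journal of Computer and System Sciences}, 57:187--199.

\bibitem[Foucart and Rauhut, 2013]{foucart2013}
Foucart, S. and Rauhut, H. (2013).
\newblock {\em A Mathematical Introduction to Compressive Sensing}.
\newblock Birkh{\"a}user.

\bibitem[Fu et~al., 2019]{fu2019}
Fu, X., Huang, K., Sidiropoulos, N.~D., and Ma, W.-K. (2019).
\newblock Nonnegative matrix factorization for signal and data analytics: identifiability, algorithms, and applications.
\newblock {\em IEEE Signal Processing Magazine}, 36(2):59--80.

\bibitem[Galicer et~al., 2019]{galicer2019}
Galicer, D., Merzbacher, M., and Pinasco, D. (2019).
\newblock The minimal volume of simplices containing a convex body.
\newblock {\em Journal of Geometric Analysis}, 29. arXiv:1707.03246.

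\bibitem[Gillis, 2020]{gillis2020}
Gillis, N. (2020).
\newblock {\em Nonnegative Matrix Factorization}.
\newblock SIAM.

\bibitem[Godsil and Gutman, 1981]{godsil1981}
Godsil, C.~D. and Gutman, I. (1981).
\newblock On the matching polynomial of a graph.
\newblock In {\em Algebraic Methods in Graph Theory}. North-Holland.

\bibitem[Gritzmann et~al., 1995]{gritzmann1995}
Gritzmann, P., Klee, V., and Larman, D. (1995).
\newblock Largest $j$-simplices in $n$-polytopes.
\newblock {\em Discrete and Computational Geometry}, 13:477--515.

\bibitem[Gr{\"o}tschel et~al., 1988]{gls1988}
Gr{\"o}tschel, M., Lov{\'a}sz, L., and Schrijver, A. (1988).
\newblock {\em Geometric Algorithms and Combinatorial Optimization}.
\newblock Springer.

\bibitem[Impagliazzo et~al., 1989]{ill1989}
Impagliazzo, R., Levin, L.~A., and Luby, M. (1989).
\newblock Pseudo-random generation from one-way functions.
\newblock In {\em Proceedings of STOC}.

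\bibitem[Impagliazzo et~al., 2001]{impagliazzo2001}
Impagliazzo, R., Paturi, R., and Zane, F. (2001).
\newblock Which problems have strongly exponential complexity?
\newblock {\em Journal of Computer and System Sciences}, 63:512--530.

\bibitem[Jerrum, 1992]{jerrum1992}
Jerrum, M. (1992).
\newblock Large cliques elude the {M}etropolis process.
\newblock {\em Random Structures and Algorithms}, 3:347--359.

\bibitem[Khachiyan, 1995]{khachiyan1995}
Khachiyan, L. (1995).
\newblock On the complexity of approximating extremal determinants in matrices.
\newblock {\em Journal of Complexity}, 11:138--153.

\bibitem[Khachiyan, 1996]{khachiyan1996}
Khachiyan, L. (1996).
\newblock Rounding of polytopes in the real number model of computation.
\newblock {\em Mathematics of Operations Research}, 21:307--320.

\bibitem[Koiran and Zouzias, 2014]{koiran2014}
Koiran, P. and Zouzias, A. (2014).
\newblock Hidden cliques and the certification of the restricted isometry property.
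\newblock {\em IEEE Transactions on Information Theory}, 60. arXiv:1211.0665.

\bibitem[Ku{\v c}era, 1995]{kucera1995}
Ku{\v c}era, L. (1995).
\newblock Expected complexity of graph partitioning problems.
\newblock {\em Discrete Applied Mathematics}, 57:193--212.

\bibitem[Nikolov, 2015]{nikolov2015}
Nikolov, A. (2015).
\newblock Randomized rounding for the largest simplex problem.
\newblock In {\em Proceedings of STOC}. arXiv:1412.0036.

\bibitem[O'Rourke et~al., 1986]{orourke1986}
O'Rourke, J., Aggarwal, A., Maddila, S., and Baldwin, M. (1986).
\newblock An optimal algorithm for finding minimal enclosing triangles.
\newblock {\em Journal of Algorithms}, 7:258--269.

\bibitem[Packer, 2002]{packer2002}
Packer, A. (2002).
\newblock {NP}-hardness of largest contained and smallest containing simplices for {V}- and {H}-polytopes.
\newblock {\em Discrete and Computational Geometry}, 28:349--377.

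\bibitem[Papadimitriou and Yannakakis, 1991]{py1991}
Papadimitriou, C.~H. and Yannakakis, M. (1991).
\newblock Optimization, approximation, and complexity classes.
\newblock {\em Journal of Computer and System Sciences}, 43:425--440.

\bibitem[Peng and Wei, 2007]{peng2007}
Peng, J. and Wei, Y. (2007).
\newblock Approximating $k$-means-type clustering via semidefinite programming.
\newblock {\em SIAM Journal on Optimization}, 18:186--205.

\bibitem[Petrank, 1994]{petrank1994}
Petrank, E. (1994).
\newblock The hardness of approximation: gap location.
\newblock {\em Computational Complexity}, 4:133--157.

\bibitem[Raghavendra and Tan, 2012]{raghavendra2012}
Raghavendra, P. and Tan, N. (2012).
\newblock Approximating {CSP}s with global cardinality constraints using {SDP} hierarchies.
\newblock In {\em Proceedings of SODA}.

\bibitem[Rudelson and Vershynin, 2008]{rudelson2008}
Rudelson, M. and Vershynin, R. (2008).
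\newblock On sparse reconstruction from {F}ourier and {G}aussian measurements.
\newblock {\em Communications on Pure and Applied Mathematics}, 61:1025--1045.

\bibitem[Sherali and Adams, 1990]{sherali1990}
Sherali, H.~D. and Adams, W.~P. (1990).
\newblock A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems.
\newblock {\em SIAM Journal on Discrete Mathematics}, 3:411--430.

\bibitem[Wang et~al., 2016]{wang2016}
Wang, T., Berthet, Q., and Plan, Y. (2016).
\newblock Average-case hardness of {RIP} certification.
\newblock {\em arXiv preprint arXiv:1605.09646}.

\bibitem[Zhou and Suri, 2002]{zhou2002}
Zhou, Y. and Suri, S. (2002).
\newblock Algorithms for a minimum volume enclosing simplex in three dimensions.
\newblock {\em SIAM Journal on Computing}, 31:1339--1357.

\end{thebibliography}

\appendix
\section{Appendix}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
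\emph{Step 1.} We use the usual iteration for $D$-optimal design \citep{khachiyan1996}. Start from the uniform distribution and, while some $\lVert v_j\rVert^2>2D$, replace $\pi$ by its mixture with the point mass at $j$, giving the latter weight $1/(2D)$. This multiplies the Gram determinant of $\one,\phi_1,\ldots,\phi_d$ by
\[
\left(1-\frac1{2D}\right)^D\left(1+\frac{\lVert v_j\rVert^2}{2D-1}\right)\ge\frac98 .
\]
That determinant never exceeds $n^D$ times its initial value, so the iteration stops after $O(D\log n)$ rational updates.

\emph{Step 2.} The operator $X_0=\one\otimes\one/2+I/(8D)$ has eigenvalues in $[1/(8D),5/8]$ and satisfies $X_0\one\le(5/8)\one$ and $\langle v_j,X_0v_l\rangle\ge1/4$. Every self-adjoint operator within spectral distance $1/(16D)$ of $X_0$ is therefore admissible. The admissible set is also bounded and has a polynomial-time separation oracle. Hence the ellipsoid method \citep{gls1988} finds, in polynomial time, a rational admissible $X$ at which the concave function $(\det X)^{1/D}$ is at least half its maximum. Write $\det X=\tau^D$. By Lemma~\ref{lem:relax}, every partition of unity satisfies
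\begin{equation}\label{eq:optbound}
\det(f_1,\ldots,f_D)^{1/D}\le(2\tau/D)^{1/2}.
\end{equation}

\emph{Step 3.} Admissibility and \eqref{eq:isotropy} give
\[
0\le(Xv_j)(l)=\langle v_l,Xv_j\rangle\le2D,\qquad\sum_j\pi_jXv_j=X\one\le\one .
\]
At stage $i$, let $k=D-i+1$ and let $\Pi$ be the projection onto the $k$-dimensional orthogonal complement of $v_{j_1},\ldots,v_{j_{i-1}}$. Under $\pi$, the variable $\lVert\Pi v_j\rVert^2$ has mean $k$ and is at most $2D$. So the eligible indices, those with $\lVert\Pi v_j\rVert^2\ge k/2$, have probability at least $k/(4D)$. If $j_i$ were drawn from $\pi$, the increment $\Phi_i-\Phi_{i-1}$ would be non-negative with mean at most $\Phi_{i-1}/(2D)$. Some eligible index therefore gives $\Phi_i\le(1+2/k)\Phi_{i-1}$. Since $\Phi_0=n\ge D$,
\[
\Phi_D\le n(D+1)(D+2)/2\le3n^3 .
\]
Using $1+x\ge2^x$ on $[0,1]$, we deduce that $\sum_iXv_{j_i}\le2D\Lambda\one$, so Lemma~\ref{lem:repair}(b) applies to the first basis. Moreover $\det(v_{j_1},\ldots,v_{j_D})^2\ge D!/2^D\ge\{D/(2e)\}^D$. The $D$th root of the determinant of the first basis is thus at least $\tau/\{2\Lambda(2eD)^{1/2}\}$, which falls short of \eqref{eq:optbound} by a factor of at most
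\[
\rho_1=4\Lambda(e/\tau)^{1/2}.
\]

\emph{Step 4.} Given $g_1,\ldots,g_{i-1}$, take a rational orthogonal basis $e_1,\ldots,e_k$ of their orthogonal complement, with norms in $[1/2,1]$. For any signs $\sigma_h$, the vector $g=\sum_h\sigma_he_h$ has norm at least $\sqrt k/2$. For each $l$ we have $\sum_he_h(l)^2\le\lVert v_l\rVert^2\le2D$. With independent uniform signs, Hoeffding's inequality bounds the probability that $\max_l|g(l)|>b$ by
\[
2n\exp\{-b^2/(4D)\}\le2ne^{-\Lambda}\le1/2 .
\]
The method of conditional expectations, applied to the exponential moments in this bound, finds signs with $\max_l|g(l)|\le b$ in polynomial time. Set $g_i=g/b$.

The members of the second basis lie between $0$ and $\one/D$, so Lemma~\ref{lem:repair}(b) applies. Since $b\le3(D\Lambda)^{1/2}$, the $D$th root of its determinant is at least
\[
\frac1{2D}\cdot\frac{(D/e)^{1/2}}{2b}\ge\frac1{12D(e\Lambda)^{1/2}},
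\]
which falls short of \eqref{eq:optbound} by a factor of at most $\rho_2=12(2e\tau D\Lambda)^{1/2}$.

\emph{Step 5.} By Lemma~\ref{lem:bary}, $\vol(\hat\Sigma)/\OPT\le\min(\rho_1,\rho_2)^D$. Finally,
\[
\min(\rho_1,\rho_2)^2\le\rho_1\rho_2=48\sqrt2\,e\,D^{1/2}\Lambda^{3/2}\le14^2D^{1/2}\Lambda^{3/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
\emph{The construction.} Let $T=2S\lceil\log_2M\rceil$ and $R=q^tT$. We use the system to generate a word of $t$ letters, one letter at a time, allowing a different point of $\mathcal C$ after each prefix. Formally, consider tuples $f=((x^\omega)_\omega,z)$, where $\omega$ ranges over the words in the alphabet $[q]$ of length $|\omega|<t$, and $z\in\R^{[q]^t\times[T]}$. Put
\[
\mu(\emptyset)=\lambda(f)=m(x^\emptyset),\qquad\mu(\omega a)=(Yx^\omega)_a .
\]
Let $\F$ be the linear space of tuples satisfying $Lx^\omega=0$ and $m(x^\omega)=\mu(\omega)$ whenever $|\omega|<t$. We embed $\F$ in $\R^n$ using coordinates of two kinds:
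\begin{equation}\label{eq:coords}
q^{|\omega|}x^\omega_j/u_j\quad(|\omega|<t),\qquad\qquad q^t\{\mu(\omega)\pm z(\omega,h)\}\quad(|\omega|=t,\ h\in[T]).
\end{equation}
This map is injective, and it sends the tuple $x^\omega=q^{-|\omega|}u$, $z=0$ to $\one$. As in Section~\ref{sec:kernels}, it defines $n$ rational points in dimension $d=\dim\F-1$.

There are at most $M$ coordinates of the first kind. The subspace $\F_0=\{f\in\F:z=0\}$ thus has dimension $D_0\in[1,M]$, and $D=D_0+R$. As $M\ge4$ and $R=2M\lceil\log_2M\rceil$, it follows that $d\le4M\log_2M$ and $n\le M+2R\le3d$. Note that $f\ge0$ exactly when every $x^\omega$ lies in $\mathcal C$ and $|z(\omega,h)|\le\mu(\omega)$ for all $\omega,h$.

Give $\F$ the inner product with norm
\[
\lVert f\rVert^2=M^{-4}\sum_{\omega,j}\left(q^{|\omega|}x^\omega_j/u_j\right)^2+T^{-1}\lVert z\rVert_2^2,
\]
and let $V=D^D\det(\one,\phi_1,\ldots,\phi_d)/d!$. Then $V^2$ is rational and computable in polynomial time. By Lemma~\ref{lem:bary},
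\begin{equation}\label{eq:optdet}
\OPT=V/(D^D\Delta),
\end{equation}
where $\Delta$ is the largest determinant of a partition of unity.

\emph{Part (ii).} Let $f\ge0$ and $\lambda=\lambda(f)$. The numbers $\mu(\omega)$ are non-negative and sum to $\lambda$ over the words of each length. Since $x^\omega\le S\mu(\omega)u$, coordinates of the first kind are at most $M\lambda$. The first term of $\lVert f\rVert^2$ is therefore at most $\lambda^2/M\le\eta^{2t}\lambda^2$, where we used $\eta\ge\lVert Yu\rVert_2=q^{-1/2}$. Flatness gives $\sum_a\mu(\omega a)^2\le\eta^2\mu(\omega)^2$, and so
\[
T^{-1}\lVert z\rVert_2^2\le\sum_{|\omega|=t}\mu(\omega)^2\le\eta^{2t}\lambda^2 .
\]
Hence $\lVert f\rVert\le\sqrt2\,\eta^t\lambda(f)$. A partition of unity has $\sum_i\lambda(f_i)=\lambda(\one)=1$. Hadamard's inequality and the inequality of arithmetic and geometric means now give $\Delta\le(\sqrt2\,\eta^t/D)^D$. With \eqref{eq:optdet}, this proves (ii).

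\emph{Part (i).} Let $x^{(1)},\ldots,x^{(q)}$ be the cover. For $i=(i_1,\ldots,i_t)\in[q]^t$, define
\[
\mu_i(\omega)=\prod_{k\le|\omega|}(Yx^{(i_k)})_{\omega_k},\qquad x_i^\omega=\mu_i(\omega)\,x^{(i_{|\omega|+1})}.
\]
These satisfy the equations defining $\F$, and on words of length $t$ the distribution $\mu_i$ is uniform on $K^t$ of them. Because $Y\bar x$ is uniform, each letter lies in the support of exactly $K$ of the vectors $Yx^{(1)},\ldots,Yx^{(q)}$.

Consider the $R\times R$ zero-one matrix with rows $(i,h')$ and columns $(\omega,h)$, both in $[q]^t\times[T]$, which has a one when $\mu_i(\omega)>0$. All its row and column sums equal $K^tT$. An $R\times R$ doubly stochastic matrix has permanent at least $R!/R^R\ge e^{-R}$ \citep{egorychev1981,falikman1981}, so our matrix has permanent at least $(K^tT/e)^R$. If its entries receive independent uniform signs, the expected squared determinant equals the permanent \citep{godsil1981}. Fix a signing $Z$ with $|\det Z|\ge(K^tT/e)^{R/2}$.

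Let $f_{i,h'}\in\F$ be the tuple consisting of $(x_i^\omega)_\omega$ and $K^{-t}$ times row $(i,h')$ of $Z$. It is non-negative. The average over $i$ of $\mu_i(\omega)$ is $q^{-|\omega|}$, and that of $x_i^\omega$ is $q^{-|\omega|}\bar x$. By \eqref{eq:coords}, the average of the $R$ vectors $f_{i,h'}$ is therefore at most $2\kappa\one$.

Next let $g_1,\ldots,g_{D_0}$ be $M^{-2}$ times an orthonormal basis of $\F_0$. Their coordinates of the first kind lie in $[-1,1]$. Every component $x^\omega$ of $\one\pm g_l$ thus belongs to $\mathcal C$, and $z=0$, so $\one\pm g_l\ge0$. That is, $|g_l|\le\one$. The vectors $g_l$ and $f_{i,h'}$ together form a block triangular matrix, with absolute determinant
\[
M^{-2D_0}\,(K^{-t}T^{-1/2})^R\,|\det Z|\ \ge\ 2^{-D}(eK^t)^{-D/2},
\]
because $M^{2D_0}\le M^{2M}\le2^R\le2^D$.

Replace each $g_l$ by $\one\pm g_l$ using Lemma~\ref{lem:repair}(a), and divide all $D$ vectors by $4\kappa D$. The resulting vectors are non-negative with sum at most $\one$. Lemma~\ref{lem:repair}(b) gives
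\[
\Delta\ge(8\sqrt e\,\kappa DK^{t/2})^{-D}\ge(14\kappa DK^{t/2})^{-D},
\]
and (i) follows from \eqref{eq:optdet}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
For each variable, use linear programming to find a point of $\mathcal P$ maximising it, and let $u_0$ be the average of these points. Then $x\le Su_0$ on $\mathcal P$. Variables that vanish at $u_0$ vanish on $\mathcal C$, and we delete them.

Identify the letters with the integers modulo $q$. Form a new system, of size $S'=qS$, with cone $\mathcal C^q$ and map
\[
Y'(x^0,\ldots,x^{q-1})_a=\sum_\sigma(Yx^\sigma)_{a-\sigma}.
\]
The point $u=(u_0/q,\ldots,u_0/q)$ is a centre. If the old system is $\eta$-flat then so is the new one, by the triangle inequality. If the old system has a $K$-sharp point, then placing that point in each of the $q$ positions in turn, with zeros elsewhere, gives a $(K,S')$-cover.

Increasing $\alpha$ slightly, we may take it to be rational. Choose an integer $c\ge1$ with $\beta-1/c>\alpha(1+1/c)$, and let $t$ be least such that $q^t\ge(S')^c$. Apply Lemma~\ref{lem:reduction} with $\kappa=S'$. Here $M=S'q^t\le(S')^{c+2}$, so the construction takes polynomial time. Also $M\le q^{t(1+1/c)}$ and $d\le4M\log_2M$. For large $q$, in the flat case,
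\[
\frac{(\eta\sqrt K)^{-t}}{20\kappa}\ge\frac{q^{t(\beta-1/c)}}{20}>d^\alpha .
\]
By \eqref{eq:gap}, the approximation to $\OPT$ is at most $d^{\alpha d}V(14\kappa K^{t/2})^D$ in the sharp case and exceeds this value in the flat case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
We use a standard consequence of the sparsification lemma \citep{impagliazzo2001}, the quasi-linear PCP theorem \citep{dinur2007} and degree reduction \citep{py1991}. Consider 3-CNF formulas on $N$ variables in which each variable occurs at least once and at most a fixed number of times. Under the exponential time hypothesis there is $\delta_0>0$ such that, for every $c<1$, time $2^{O(N^c)}$ does not suffice to distinguish satisfiable formulas from those in which every assignment violates at least a fraction $\delta_0$ of the clauses. Call the latter \emph{negative} instances.

We may assume $\epsilon<1/6$. Fix an integer $r\ge2$ with $(r-1)^2/(6r^2)>1/6-\epsilon$. By adding unused variables, which increases $N$ by a constant factor, we may assume that $N=s^r$ with $s$ a large power of two. Because occurrences are bounded, there is a constant $\delta>0$ such that, for any assignment in a negative instance, any set of variables meeting all violated clauses has at least $\delta N$ members.

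Identify the variables with the points of $\mathbb F_s^r$. This space has $W=s(N-1)/(s-1)\le2N$ affine hyperplanes, each of size $w=N/s$. A uniformly random hyperplane contains a given point with probability $1/s$, and two given points with probability at most $1/s^2$.

A \emph{local distribution of level $\ell$} \citep{sherali1990} specifies a distribution on the assignments of each set of at most $\ell$ variables. These distributions must have consistent marginals, and give no mass to an assignment violating a clause within its set. Conditioning on the values of at most $k$ variables yields a local distribution of level $\ell-k$. Write $\mathrm{cp}(H)$ for the collision probability, that is, the sum of squared probabilities, of the distribution on a set $H$. We claim that, in a negative instance, every local distribution of level $2w$ satisfies
\begin{equation}\label{eq:collision}
\E_H\,\mathrm{cp}(H)\le C_1/w,
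\end{equation}
where $H$ is a random hyperplane and $C_1$ depends only on $\delta$.

To prove the claim, we first reduce correlations by conditioning, following \citet{barak2011} and \citet{raghavendra2012}. Let $\Gamma$ denote the $N\times N$ matrix of pairwise covariances. Conditioning on variable $i$ lowers the expected variance of variable $j$ by $\Gamma_{ij}^2/\Gamma_{ii}\ge\Gamma_{ij}^2$, both sides being read as zero if $\Gamma_{ii}=0$. The average variance lies in $[0,1]$. Hence there is $k<w$ such that, after conditioning on the values of $k$ independent uniformly chosen variables,
\[
\E\lVert\Gamma\rVert_{\mathrm F}^2\le N^2/w=s^2w .
\]
Collision probability is convex, so it is enough to prove \eqref{eq:collision} on average over these conditional distributions. Their principal submatrices $\Gamma_H$ satisfy
\[
\E\lVert\Gamma_H\rVert_{\mathrm F}^2\le N/s+s^{-2}\,\E\lVert\Gamma\rVert_{\mathrm F}^2\le2w .
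\]

Fix one conditional distribution, and call a variable \emph{undecided} if its mean lies in $[1/3,2/3]$. Round every variable to its more likely value. A clause with no undecided variable is then satisfied, since by a union bound its rounded values have positive probability. So at least $\delta N$ variables are undecided. The number of them in $H$ has mean at least $\delta w$ and variance at most its mean. By Chebyshev's inequality, this number is at least $\delta w/2$ except with probability at most $4/(\delta w)$.

For such an $H$, let $p_\xi$ be the probability of the assignment $\xi\in\{0,1\}^H$, and let $\bar\xi$ be the mean. Every $\xi$ has $\lVert\xi-\bar\xi\rVert_2^2\ge\delta w/18$, so
\[
\lVert\Gamma_H\rVert_{\mathrm F}^2=\sum_{\xi,\xi'}p_\xi p_{\xi'}\langle\xi-\bar\xi,\xi'-\bar\xi\rangle^2\ge\mathrm{cp}(H)\,(\delta w/18)^2 .
\]
Averaging proves \eqref{eq:collision}, with $C_1=4/\delta+648/\delta^2$.

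Now take the polytope of local distributions of level $(r+1)w$, which has a description of size $2^{O(w\log N)}$. If it is empty, the formula is unsatisfiable. For hyperplanes $H_1,\ldots,H_r$, let $\xi\in\{0,1\}^{rw}$ list the values on each hyperplane in turn. The collision probability of the first $j$ blocks of $\xi$ is a sum over the values of the first $j-1$ blocks, each term being their squared probability times the conditional collision probability on $H_j$. The conditional local distributions have level at least $2w$. In a negative instance, $r$ applications of \eqref{eq:collision} therefore bound the collision probability of $\xi$, averaged over independent hyperplanes, by $(C_1/w)^r$.

We shorten $\xi$ by hashing, as in the leftover hash lemma \citep{ill1989}. Let $Q=w^r$, a power of two, and for $\theta\in\mathbb F_Q$ put $h_\theta(\xi)=\sum_k\xi_k\theta^{k-1}$. Two distinct strings collide for at most $rw$ values of $\theta$. The letters of our system are the tuples $(H_1,\ldots,H_r,\theta,a)$ with $a\in\mathbb F_Q$, so that $q=W^rQ^2\le2^rN^{3r}$. With $K=W^rQ$, let $Y$ assign to such a letter $1/K$ times the probability that $h_\theta(\xi)=a$.

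A satisfying assignment gives a $K$-sharp point. In a negative instance, every feasible point $x$ has
\[
K\lVert Yx\rVert_2^2\le(C_1/w)^r+rw/Q=O\big(N^{-(r-1)^2/r}\big).
\]
Thus, for any fixed $\beta<(r-1)^2/(6r^2)$ and large $N$, the system is $\eta$-flat with $\eta\sqrt K\le q^{-\beta}$. By Lemma~\ref{lem:transfer}, an algorithm achieving the factor $d^{(1/6-\epsilon)d}$ would distinguish the two cases in time $2^{O(w\log N)}=2^{O(N^{1-1/r}\log N)}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(c)]
For some $\delta\in(0,1)$, it is NP-hard to distinguish 3-colourable graphs from graphs in which every 3-colouring leaves at least a fraction $\delta$ of the edges monochromatic \citep{petrank1994}. Given a graph with $K$ edges, introduce a non-negative variable for each edge and each of the six proper colourings of its ends. Require that all edges have the same total mass, and that edges sharing a vertex have the same marginal at that vertex. Let $Y$ be the identity. This is a system with $S=q=6K$, and the uniform vector $u$ is a centre.

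A proper colouring gives a $K$-sharp point. Its six images under permutations of the colours have average $u$, and repeating each of them $K$ times gives a $(K,1)$-cover.

In the other case, let $x\in\mathcal P$. Then $Kx$ specifies a probability distribution on each edge. Give each vertex a most likely colour. An edge whose distribution has an atom greater than $1/2$ is then properly coloured. So at least a fraction $\delta$ of the edges have collision probability at most $1/2$, and $K\lVert x\rVert_2^2\le1-\delta/2$.

Choose a constant $t$ with $(1-\delta/2)^{-t/2}>20C$. The construction of Lemma~\ref{lem:reduction} takes polynomial time, and the gap \eqref{eq:gap} exceeds $C^D\ge C^d$.
\end{proof}

\end{document}
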